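\documentclass[12pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Jac}{\operatorname{Jac}}
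\newcommand{\di}{\,\mathrm{d}}

\begin{document}

\title[Topological rigidity of generic Anosov actions]{Topological rigidity of generic Anosov group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a topological conjugacy between Anosov actions is $C^\infty$ when the first action is generated by an Anosov diffeomorphism with a dominant expanding direction and a generic diffeomorphism, or is a $C^1$-small perturbation of a Zariski dense linear action on a torus. Neither action needs to be algebraic or to preserve a volume. In the first case a spectral inequality is required if the stable and unstable dimensions are equal and greater than one.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{Main results}
Let $\alpha$ be an action of a group $\Gamma$ by $C^\infty$ diffeomorphisms $\alpha^\gamma$ on a closed connected manifold $M$ of dimension $d\geq2$. A {\bf topological conjugacy} from $\alpha$ to a $C^\infty$ action $\beta$ on a manifold $N$ is a homeomorphism $h:M\to N$ with $h\circ\alpha^\gamma=\beta^\gamma\circ h$ for all $\gamma$. If $\alpha$ is generated by one Anosov diffeomorphism, structural stability produces many such $h$ that are not differentiable. We show that they disappear once a generic second generator is added.

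Call an Anosov diffeomorphism $g$ {\bf proximal} if there are a continuous invariant splitting $TM=E\oplus E^c$ with $\dim E=1$, a continuous Riemannian metric for which this splitting is orthogonal, and constants $1<\kappa<\lambda$, such that at every point
\begin{equation}\label{Prox}
\|Dg|_{E^c}\|\leq\kappa,\qquad \|Dg|_E\|\geq\lambda .
\end{equation}
Call it {\bf asymmetric} if these data can be chosen so that, in addition,
\begin{equation}\label{Asym}
|\det D_xg|^{2/d}\,\|(D_xg)^{-1}\|\leq\kappa\quad\text{for all }x\in M .
\end{equation}
Both properties are $C^1$-open. A hyperbolic toral automorphism is proximal when its largest eigenvalue modulus is attained only once. It is then asymmetric if its spectral radius exceeds that of its inverse.

\begin{theorem}\label{Main}
Let $f$ be a transitive proximal $C^\infty$ Anosov diffeomorphism of $M$. If $\dim E^s_f=\dim E^u_f\geq2$, assume that $f$ is asymmetric. Then there is a $C^1$-open and $C^\infty$-dense set $\cG\subset\Diff^\infty(M)$ with the following property.

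Let $\varphi\in\cG$, and let $h$ be a homeomorphism from $M$ onto a smooth manifold such that $hfh^{-1}$ is a $C^\infty$ Anosov diffeomorphism and $h\varphi h^{-1}$ is a $C^\infty$ diffeomorphism. Then $h$ is a $C^\infty$ diffeomorphism.
\end{theorem}

The conclusion is false for $\varphi=\mathrm{id}$, although $\cG$ accumulates on the identity. So the rigidity is a nonlinear effect, and it occurs even when the group induced on homology is cyclic.

An Anosov diffeomorphism of codimension one is transitive \cite{N70}, and either it or its inverse is proximal. Hence we have:

\begin{corollary}\label{Codim1}
The conclusion of Theorem \ref{Main} holds for every $C^\infty$ Anosov diffeomorphism of codimension one, and in particular for every $C^\infty$ Anosov diffeomorphism in dimensions two and three.
\end{corollary}

Near a linear action of a large group no genericity is needed.

\begin{theorem}\label{Zariski}
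Let $\Gamma$ be finitely generated, let $\rho:\Gamma\to\SL(d,\bZ)$ have Zariski dense image, and let $a\in\Gamma$ be such that $\rho^a$ is hyperbolic. Then $\rho$ has a $C^1$-neighborhood $\cU$, in the space of $C^\infty$ actions of $\Gamma$ on $\bT^d$, with the following property. Every topological conjugacy from an action $\alpha\in\cU$ to a $C^\infty$ action $\beta$ with $\beta^a$ Anosov is a $C^\infty$ diffeomorphism. In particular, the topological and the smooth classifications of the actions in $\cU$ coincide.
\end{theorem}

If $\Gamma$ is free, its generators can be perturbed independently. A typical $\alpha\in\cU$ then has no global fixed point, and is not topologically conjugate to $\rho$.

In both theorems the second action may be far from the first, and $N$ is not assumed to be diffeomorphic to $M$. We do use the Anosov element of the second action, and we do not know whether that assumption can be dropped. We also leave open whether Theorem \ref{Main} holds for all transitive Anosov diffeomorphisms.

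\subsection{Background of the problem}
Known results that make a conjugacy between discrete Anosov actions smooth are mainly of two kinds.

In the first kind, one of the actions is algebraic. For abelian groups of higher rank this line of work runs from Katok and Lewis \cite{KL91} to Fisher, Kalinin and Spatzier \cite{FKS13} and Rodriguez Hertz and Wang \cite{RHW14}. For lattices of higher rank see \cite{BRHW17}. Those proofs use commuting elements. Cawley \cite{C92} showed that commutation is not necessary, by proving $C^{1+\text{H\"older}}$ regularity for Zariski dense subgroups of $\SL(2,\bZ)$. The result closest to ours is due to Gorodnik, Hitchman and Spatzier \cite{GHS08}. They proved that a topological conjugacy between the linear action of a finitely generated Zariski dense subgroup of $\SL(d,\bZ)$ and a $C^1$-close smooth action is $C^\infty$. More recently, Brown and Shi \cite{BS26} linearized tuples of Anosov diffeomorphisms whose random Lyapunov exponents agree with those of an algebraic model.

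In the second kind, both systems may be nonlinear, but their derivatives are assumed to match at periodic points. See \cite{dlL92,GRH21}. In dimension four and higher, even this assumption does not suffice for a single diffeomorphism \cite{dlL92}.

Neither kind of result addresses the following question.

\begin{question}\label{Q}
Which Anosov actions, with no algebraic model and no relations among the generators, have the property that every topological conjugacy to another Anosov action is smooth? Is this property typical?
\end{question}

Theorem \ref{Main} answers the second part positively for the diffeomorphisms $f$ that it covers. Theorem \ref{Zariski} extends the toral theorem of \cite{GHS08} from the single action $\rho$ to an open set of actions, and it removes the closeness of the second action. Both follow from one criterion, Theorem \ref{Criterion}.

The relevant structure is the web formed by all the translates of the stable and unstable foliations. Homeomorphisms between sufficiently rich \emph{smooth} webs are known to be smooth, by the work of Dufour and Jean \cite{DJ85}. Our foliations are only H\"older, and their holonomies are in general not Lipschitz. We will use instead the Jacobians of the holonomies.

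\subsection{Organization of paper}
The plan is to construct a candidate for the derivative of $h$ before anything is known about its differentiability. Section \ref{secPrelim} states the criterion and collects standard facts.

In Section \ref{secJac} we show that $h$ has a continuous Jacobian along stable leaves. Absolute continuity comes from three foliations and Fubini's theorem, much as in the classical proof of the uniqueness of Haar measure. The transversality that this requires in $N$ is supplied by a degree argument.

In Section \ref{secDer} the Jacobians along the translates of the stable foliation are shown to fit together into one linear map between exterior powers of the tangent spaces. A theorem of Chow turns this map into a conjugacy between the derivative cocycles. It follows that $h$ is bi-Lipschitz, and then that it is smooth along a foliation by curves. As in \cite{GHS08}, the translates of this fast foliation give smoothness in all directions.

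Section \ref{secGen} proves that the hypothesis of the criterion is open and dense, and Section \ref{secConc} assembles the proofs. The regularity lemma used at the end is proved in Appendix \ref{secReg}.

\section{Preliminaries}\label{secPrelim}

\subsection{Ample actions}
A family of $i$-dimensional subspaces $Z$ of a real vector space $V$ will be called {\bf quadratically dense} if every quadratic form on $\Lambda^iV$ that vanishes on all the lines $\Lambda^iZ$ vanishes on all decomposable vectors. Zariski dense subsets of the Grassmannian have this property. By testing squares of linear forms, one sees that the lines $\Lambda^iZ$ of a quadratically dense family span $\Lambda^iV$.

For a subbundle $\cE\subset TM$ and $\eta\in\Gamma$, write $\cE_\eta=D\alpha^\eta(\cE)$. The same subscript denotes the image of a foliation. Thus
\begin{equation}\label{Equiv}
D\alpha^\gamma\big(\cE_\eta(x)\big)=\cE_{\gamma\eta}(\alpha^\gamma x).
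\end{equation}

\begin{definition}\label{Ample}
The action $\alpha$ is {\bf ample} with respect to $a,b\in\Gamma$ if:
\begin{enumerate}
\item $f=\alpha^a$ is a transitive Anosov diffeomorphism, with splitting $E^s\oplus E^u$;
\item $g=\alpha^b$ is a transitive proximal Anosov diffeomorphism, with splitting $E\oplus E^c$, and $g$ is asymmetric if $\dim E^s=\dim E^u\geq2$;
\item for each $\cE\in\{E^s,E^u,E,E^c\}$ and each $x\in M$, the family $\{\cE_\eta(x)\}_{\eta\in\Gamma}$ is quadratically dense in $T_xM$.
\end{enumerate}
\end{definition}

The case $a=b$ is allowed.

\begin{theorem}\label{Criterion}
Let $\alpha$ be ample with respect to $a,b$. Then every topological conjugacy from $\alpha$ to a $C^\infty$ action $\beta$ with $\beta^a$ Anosov is a $C^\infty$ diffeomorphism.
\end{theorem}

\subsection{Strong unstable foliations}\label{secFol}
Distances and volumes refer to fixed smooth Riemannian metrics. Let $\psi$ be a $C^\infty$ diffeomorphism of a closed manifold with a continuous invariant splitting $U\oplus V$. Suppose that, for some continuous metric and some $1<\kappa<\lambda$, we have $\|D\psi|_V\|\leq\kappa$ and $\|(D\psi|_U)^{-1}\|\leq\lambda^{-1}$. Then $U$ is tangent to a foliation $\cW$ whose leaves are $C^\infty$ and vary continuously in the $C^\infty$ topology. For fixed $\sigma\in(\kappa,\lambda)$ and small $\epsilon$, the set
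\begin{equation}\label{LocalLeaf}
\{y:\dist(\psi^{-n}x,\psi^{-n}y)\leq\epsilon\sigma^{-n}\text{ for all }n\geq0\}
\end{equation}
is a neighborhood of $x$ in $\cW(x)$ of size comparable to $\epsilon$. See \cite{HPS77}.

We call such a $\cW$ a {\bf strong unstable foliation}. The class contains the stable and unstable foliations of an Anosov diffeomorphism, and the foliation tangent to $E$ whenever \eqref{Prox} holds. It is preserved by diffeomorphisms.

For a subspace $Z$ of the tangent space at $x$ with $\dim Z=\dim V$, let $\omega(Z)$ be the absolute value of the determinant of the orthogonal projection $Z\to U(x)^\perp$. Put $Q=|\det D\psi|/|\det D\psi|_U|$. The absolute continuity theorem reads as follows.

\begin{theorem}[\cite{AS67,PS72,BP74}]\label{AC}
A local holonomy $\pi:S_1\to S_2$ along $\cW$ between smooth transversals is absolutely continuous. Its Jacobian is continuous and positive, and with $y=\pi(x)$ it equals
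\begin{equation}\label{JacFormula}
\Jac\pi(x)=\frac{\omega(T_xS_1)}{\omega(T_yS_2)}\prod_{n\geq1}\frac{Q(\psi^{-n}y)}{Q(\psi^{-n}x)} .
\end{equation}
\end{theorem}

\begin{corollary}\label{ACcor}
\begin{enumerate}
\item Suppose $S_1$ and $S_2$ both pass through $x$, and let $P:T_xS_1\to T_xS_2$ be the projection along $U(x)$. Then $\Jac\pi(x)=|\det P|$, and $\pi$ and $P$ transport orientations at $x$ in the same way.
\item In a small foliation box with plaques $\cW_{\rm loc}(z)$, indexed by a smooth transversal $S_0$, the measure $\int_{S_0}\Vol_{\cW_{\rm loc}(z)}\di z$ is bounded by a constant multiple of the Riemannian volume.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The first claim is \eqref{JacFormula} with $y=x$. Within distance $O(r)$ of $x$, the tangent spaces of the leaves tend to $U(x)$ as $r\to0$. So $\pi$ is differentiable at the point $x$ with derivative $P$, which gives the second claim.

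(2) Slice the box by a smooth family of transversals, and apply Fubini's theorem and the bounds on \eqref{JacFormula}.
\end{proof}

If $\dim U=1$, the leaves carry {\bf affine parametrizations} \cite{KL91}. These are $C^\infty$ diffeomorphisms $\Psi_x:U(x)\to\cW(x)$, depending continuously on $x$ in the $C^\infty$ topology on compact sets, with
\begin{equation}\label{Affine}
\Psi_x(0)=x,\qquad D_0\Psi_x=\mathrm{id},\qquad\psi\circ\Psi_x=\Psi_{\psi x}\circ D_x\psi .
\end{equation}

\subsection{Transitive Anosov diffeomorphisms}\label{secSRB}
Let $f$ be a transitive $C^\infty$ Anosov diffeomorphism of a connected manifold. We use the following facts \cite{B75,PS82,KH95}. Every unstable leaf is dense, and Lebesgue almost every point has a dense forward orbit. There is exactly one invariant probability measure $m_f$ with absolutely continuous conditional measures on stable plaques, namely the SRB measure of $f^{-1}$. It has full support, and on the plaque through $y$ its conditional density is proportional to the continuous function
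\begin{equation}\label{Density}
r(y,z)=\prod_{n\geq0}\frac{|\det Df|_{E^s}(f^nz)|}{|\det Df|_{E^s}(f^ny)|}.
\end{equation}

\subsection{General settings}
Throughout Sections \ref{secJac} and \ref{secDer}, $\alpha$ is ample with respect to $a,b$, and $h:M\to N$ conjugates it to $\beta$, where $f'=\beta^a$ is Anosov. Objects attached to $\beta$ carry a prime. Replacing $a$ by $a^{-1}$ if necessary, we assume
\[
k:=\dim E^s\leq d/2 .
\]

A conjugacy between Anosov diffeomorphisms is H\"older, as is its inverse \cite[Theorem 19.1.2]{KH95}. It matches local stable and unstable manifolds. Since $h$ is equivariant, it therefore carries the foliations $\cW^s_\eta$ and $\cW^u_\eta$ to $\cW'^s_\eta$ and $\cW'^u_\eta$ for every $\eta\in\Gamma$, and it intertwines their holonomies. In particular $\dim E'^s=k$. Nothing is assumed about the relative position of the primed foliations for different $\eta$.

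\section{Jacobians of the conjugacy along stable foliations}\label{secJac}

\subsection{Transversality}
Topologically transverse submanifolds can be tangent. Absolute continuity prevents this from happening everywhere.

\begin{lemma}\label{Degree}
Let $B$ be a small open foliation box of a strong unstable foliation $\cW$ of codimension $k$, and let $\pi:B\to S_0$ be the projection along plaques onto a smooth transversal. Suppose that a smooth submanifold $S\subset B$ contains a topological $k$-disc on which $\pi$ is injective. Then $T_xS+T_x\cW=T_xB$ for some $x\in S$.
\end{lemma}

\begin{proof}
Use smooth coordinates to regard $B$ and $S_0$ as open subsets of $\bR^d$ and $\bR^k$. Let $\tau_0:D^k\to S$ parametrize the disc. The injective map $\pi\circ\tau_0$ has degree $\pm1$ over some ball $O\subset S_0$ whose closure misses the image of $\partial D^k$. Let $\tau:D^k\to S$ be smooth and uniformly close to $\tau_0$. For small $\epsilon$ and all $v$ in the ball $B_\epsilon\subset\bR^d$, the map $\pi\circ(\tau+v)$ still has non-zero degree over $O$. So for every $z\in O$ the image of
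\[
D^k\times\cW_{\rm loc}(z)\to\bR^d,\qquad(u,y)\mapsto y-\tau(u),
\]
contains $B_\epsilon$.

Suppose that the conclusion fails. Then the image of $D_u\tau$ and the space $T_{\tau(u)}\cW$ never span $\bR^d$. Since $T\cW$ is continuous, the Jacobian of the map above is at most $\delta(\epsilon)$ wherever $|y-\tau(u)|<\epsilon$, where $\delta(\epsilon)\to0$ as $\epsilon\to0$. By the area formula,
\[
\Vol(B_\epsilon)\leq\delta(\epsilon)\int_{D^k}\Vol_{\cW_{\rm loc}(z)}\big(\tau(u)+B_\epsilon\big)\di u .
\]
Integrate over $z\in O$ and use Corollary \ref{ACcor}(2). This gives
\[
\Vol(O)\Vol(B_\epsilon)\leq C\delta(\epsilon)\Vol(B_\epsilon),
\]
which is false for small $\epsilon$.
\end{proof}

\begin{corollary}\label{Trans}
Let $\eta,\zeta\in\Gamma$ and let $\cX$ be $\cW^s_\eta$ or $\cW^u_\eta$. Consider the open subsets of $M$
\begin{align*}
O&=\{x:T_x\cX+E^u_\zeta(x)=T_xM\},\\
O'&=\{x:T_{hx}\cX'+E'^u_\zeta(hx)=T_{hx}N\}.
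\end{align*}
Then $O\cap O'$ is dense in $O\cup O'$.
\end{corollary}

\begin{proof}
If $x\in O$, the leaf $\cX(x)$ contains arbitrarily small $k$-discs through $x$ that are transverse to $\cW^u_\zeta$. The local projection along $\cW^u_\zeta$ is injective on them, and $h$ preserves this property. Lemma \ref{Degree}, applied to small neighborhoods of $hx$ in $\cX'(hx)$, gives points of $O'$ arbitrarily close to $x$. They lie in $O$ because $O$ is open. The case $x\in O'$ is symmetric.
\end{proof}

\subsection{Absolute continuity}

\begin{proposition}\label{Nonsing}
The restriction of $h$ to each leaf of $\cW^s$ is absolutely continuous, and so is its inverse.
\end{proposition}

\begin{proof}
Fix a point of $M$, and a $k$-dimensional subspace $Z$ of $E^u$ at that point. This is possible since $k\leq d-k$. Wedge products with $\Lambda^kE^s$ and with $\Lambda^kZ$ define two linear forms on $(d-k)$-vectors. Their product is non-zero on any common complement of $E^s$ and $Z$. By quadratic density there is $\eta\in\Gamma$ with
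\begin{equation}\label{Three}
E^s\oplus E^u_\eta=TM,\qquad E^u+E^u_\eta=TM
\end{equation}
on a non-empty open set. By Corollary \ref{Trans}, there is a point $p$ such that \eqref{Three} holds near $p$ and its primed version holds near $hp$.

Let $X\subset\cW^s(p)$ and $Y\subset\cW^u(p)$ be small discs around $p$. For $x\in X$ and $y\in Y$, let $[x,y]$ be the point of $\cW^u_{\rm loc}(x)\cap\cW^s_{\rm loc}(y)$. Let $\pi$ be the local projection onto $\cW^s(p)$ along $\cW^u_\eta$, and put
\[
\Phi(x,y)=\pi[x,y].
\]
Denote by $\mu$ the volume on $\cW^s(p)$. Denote by $\mu'$ and $\nu'$ the pullbacks under $h$ of the volumes on $\cW'^s(hp)$ and $\cW'^u(hp)$. We need one observation in each manifold.

In $M$, for fixed $y$, the map $\Phi(\cdot,y)$ is a holonomy along $\cW^u$ followed by a holonomy along $\cW^u_\eta$. So it sends $\mu$-null sets to $\mu$-null sets.

In $N$, for fixed $x$, the map $\Phi(x,\cdot)$ becomes a stable holonomy onto the plaque $\cW'^u_{\rm loc}(hx)$, followed by the projection along $\cW'^u_\eta$. By the primed version of \eqref{Three}, this plaque can locally be sliced smoothly into $k$-discs transverse to $\cW'^u_\eta$. On each disc the projection is a holonomy. By Fubini's theorem, the preimage of a $\mu'$-null set under $\Phi(x,\cdot)$ is $\nu'$-null.

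Now let $K\subset\cW^s(p)$ be a Borel set with $\mu'(K)=0$. By the second observation, $\Phi^{-1}(K)$ is null for the mixed product measure $\mu\times\nu'$. Integrating in the other order and using the first observation, we get
\[
\mu\big(K\cap\Phi(X,y)\big)=0\qquad\text{for $\nu'$-almost every }y .
\]
Since $\Phi(\cdot,p)$ is the identity, $\Phi(X,y)$ contains a fixed neighborhood of $p$ for all $y$ near $p$. Hence $\mu\ll\mu'$ near $p$. The conditions on $p$ are symmetric in $M$ and $N$, so $\mu$ and $\mu'$ are equivalent on a neighborhood $X_0$ of $p$ in $\cW^s(p)$.

The unstable leaf of any $q\in M$ is dense, and so it meets $X_0$. The holonomy along this leaf maps a neighborhood of $q$ in $\cW^s(q)$ into $X_0$, and it preserves null sets in both directions, in $M$ and in $N$. This transfers the conclusion to $q$.
\end{proof}

The next step is a standard use of SRB measures. We follow the argument of \cite[\S4.3]{RHW14}; see also \cite{dlL92}.

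\begin{lemma}\label{ContJac}
There is a continuous function $j:M\to(0,\infty)$ such that $h^*\Vol_{\cW'^s(hx)}=j\Vol_{\cW^s(x)}$ for every $x$.
\end{lemma}

\begin{proof}
By Proposition \ref{Nonsing}, $h_*m_f$ has absolutely continuous conditional measures on stable plaques. So $h_*m_f=m_{f'}$. Take a product box $[X,Y]$ around any point. As $h$ matches conditional measures, for a dense set of $y\in Y$ there is $c(y)>0$ such that
\begin{equation}\label{Cond}
h^*\big(r'(hy,\cdot)\Vol_{\cW'^s(hy)}\big)=c(y)\,r(y,\cdot)\Vol_{\cW^s(y)}\quad\text{on }[X,y].
\end{equation}
Fix a non-zero continuous function $\chi\geq0$ with compact support in $X$, and integrate the function $[x,y]\mapsto\chi(x)$ against both sides. This shows that $c$ extends to a continuous positive function on $Y$. Both sides of \eqref{Cond} are then weakly continuous in $y$, so they agree for all $y$. Thus $j(z)=c(y)r(y,z)/r'(hy,hz)$ for $z\in[X,y]$.
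\end{proof}

\subsection{Relations between the Jacobians}
Since $h=\beta^\eta\circ h\circ(\alpha^\eta)^{-1}$, the map $h$ has a continuous positive Jacobian along each foliation $\cW^s_\eta$. We record it, together with its sign, as a linear isomorphism between lines,
\[
A_\eta(x):\Lambda^kE^s_\eta(x)\to\Lambda^kE'^s_\eta(hx).
\]
The norm of $A_\eta(x)$ is the Jacobian at $x$, and $A_\eta(x)$ transports orientations as the homeomorphism $h:\cW^s_\eta(x)\to\cW'^s_\eta(hx)$ does. It is continuous in $x$, and the chain rule gives
\begin{equation}\label{Chain}
A_{\gamma\eta}(\alpha^\gamma x)\circ\Lambda^kD_x\alpha^\gamma=\Lambda^kD_{hx}\beta^\gamma\circ A_\eta(x).
\end{equation}

Let $P_\zeta(x):\Lambda^kT_xM\to\Lambda^kE^s_\zeta(x)$ be the $k$-th exterior power of the projection onto $E^s_\zeta(x)$ along $E^u_\zeta(x)$. Its kernel consists of the $k$-vectors whose wedge product with $\Lambda^{d-k}E^u_\zeta(x)$ vanishes.

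\begin{proposition}\label{Match}
For all $\eta,\zeta\in\Gamma$ and $x\in M$,
\begin{equation}\label{MatchEq}
P'_\zeta(hx)\circ A_\eta(x)=A_\zeta(x)\circ P_\zeta(x)\quad\text{on }\Lambda^kE^s_\eta(x).
\end{equation}
\end{proposition}

\begin{proof}
Let $O,O'$ be as in Corollary \ref{Trans}, with $\cX=\cW^s_\eta$. For $x\in O\cap O'$, let $\pi$ be the local holonomy along $\cW^u_\zeta$ from $\cW^s_\eta(x)$ to $\cW^s_\zeta(x)$, and let $\pi'$ be its counterpart in $N$. Then $\pi'\circ h=h\circ\pi$ near $x$. All four maps have continuous Jacobians, so we may compare the Jacobians and the orientations of the two compositions at the point $x$. By Corollary \ref{ACcor}(1), the result is \eqref{MatchEq}.

By continuity and Corollary \ref{Trans}, the identity holds on $O\cup O'$. Outside this set both sides vanish.
\end{proof}

\section{Construction of the derivative}\label{secDer}

\subsection{A conjugacy between exterior powers}

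\begin{lemma}\label{Tmap}
There is a continuous family of linear isomorphisms $T_x:\Lambda^kT_xM\to\Lambda^kT_{hx}N$ that send decomposable vectors to decomposable vectors and satisfy
\begin{equation}\label{TEq}
T_{\alpha^\gamma x}\circ\Lambda^kD_x\alpha^\gamma=\Lambda^kD_{hx}\beta^\gamma\circ T_x\qquad\text{for all }\gamma\in\Gamma .
\end{equation}
\end{lemma}

\begin{proof}
Fix $x$ and let $l=\binom dk$. By ampleness there are $\eta_1,\dots,\eta_l$ such that $\Lambda^kT_xM$ is the direct sum of the lines $\Lambda^kE^s_{\eta_i}(x)$. Since the lines $\Lambda^{d-k}E^u_\zeta(x)$ span $\Lambda^{d-k}T_xM$, there are also $\zeta_1,\dots,\zeta_l$ such that the $P_{\zeta_j}(x)$ have no common kernel.

Define $T_x$ to be $A_{\eta_i}(x)$ on the $i$-th line. By Proposition \ref{Match}, $P'_{\zeta_j}T_x=A_{\zeta_j}P_{\zeta_j}$ for all $j$. Hence $T_x$ is an isomorphism, and the $P'_{\zeta_j}$ have no common kernel. For an arbitrary $\eta$, the same proposition shows that $P'_{\zeta_j}(T_x-A_\eta)$ vanishes on $\Lambda^kE^s_\eta(x)$ for all $j$. Therefore
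\begin{equation}\label{TA}
T_x=A_\eta(x)\quad\text{on }\Lambda^kE^s_\eta(x),\text{ for every }\eta\in\Gamma .
\end{equation}
So $T_x$ does not depend on the choices. It is continuous because the same $\eta_i$ serve at nearby points, and \eqref{TEq} follows from \eqref{Chain}.

The decomposable vectors in $\Lambda^kT_{hx}N$ are the common zeros of the Pl\"ucker quadrics. If $q$ is one of these, then $q\circ T_x$ vanishes on every line $\Lambda^kE^s_\eta(x)$ by \eqref{TA}. By quadratic density it vanishes on all decomposable vectors.
\end{proof}

\begin{theorem}[Chow \cite{C49}]\label{Chow}
Let $0<k<d$. A linear automorphism of $\Lambda^k\bC^d$ that preserves the set of decomposable vectors has the form $\Lambda^kF$ or, if $d=2k$, possibly the form $*\Lambda^kF$. Here $F\in\GL(d,\bC)$ and $*$ is the complex linear extension of the Hodge star.
\end{theorem}

\begin{corollary}\label{Dichotomy}
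There are linear isomorphisms $F_x:T_xM\to T_{hx}N$, defined up to sign and continuous up to sign, for which one of the following holds.
\begin{enumerate}
\item For all $x$ and $\gamma$,
\begin{equation}\label{FEq}
D_{hx}\beta^\gamma=\pm F_{\alpha^\gamma x}\circ D_x\alpha^\gamma\circ F_x^{-1}.
\end{equation}
\item We have $d=2k\geq4$, and there is $C$ such that for all $x$ and $\gamma$,
\begin{equation}\label{DualEq}
\|D_{hx}\beta^\gamma\|\leq C\,|\det D_x\alpha^\gamma|^{2/d}\,\|(D_x\alpha^\gamma)^{-1}\| .
\end{equation}
\end{enumerate}
\end{corollary}

\begin{proof}
If $k=1$, take $F=T$. Let $k\geq2$. The real points of the complex Grassmannian are Zariski dense. So the complexification of $T_x$ maps the Grassmannian into the Grassmannian, and onto it by irreducibility. Thus Theorem \ref{Chow} applies. The map $\Lambda^kF$ determines $F$ up to a root of unity. As $T_x$ is real, $\overline F$ is proportional to $F$, and so $F$ is a complex multiple of a real map. After rescaling,
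\[
T_x=\pm\Lambda^kF_x\qquad\text{or}\qquad T_x=\pm*\Lambda^kF_x ,
\]
with $F_x$ real and unique up to sign. The two forms exclude each other, because $*$ interchanges the two families of maximal linear subspaces of the Grassmannian. Also $F\mapsto\Lambda^kF$ is a proper map between general linear groups, as one sees from singular values. So each form occurs on a closed set of points $x$, and $\pm F_x$ is continuous there. Since $M$ is connected, the same form occurs everywhere.

For the first form, \eqref{TEq} gives \eqref{FEq}. For the second, put $A=D_x\alpha^\gamma$ and $B=D_{hx}\beta^\gamma$. Since $*^{-1}(\Lambda^kB)*=\pm|\det B|\,\Lambda^k\big((B^{\top})^{-1}\big)$, equation \eqref{TEq} gives
\[
|\det B|^{1/k}(B^{\top})^{-1}=\pm F_{\alpha^\gamma x}AF_x^{-1}.
\]
Taking determinants shows that $|\det B|/|\det A|$ is bounded. Solving for $B^\top$ then gives \eqref{DualEq}.
\end{proof}

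\subsection{Lipschitz continuity}
We measure the distance between nearby points by the time needed to separate them. In this part, norms of tangent vectors of $M$ refer to the metric in \eqref{Prox}. Put
\[
J_n(x)=\|D_xg^n|_E\|=\|D_xg^n\| .
\]
The next lemma uses only \eqref{Prox} and the fact that at every point the hyperplanes $E^c_\eta$ have zero intersection.

\begin{lemma}\label{Separate}
There are a finite set $\Omega\subset\Gamma$ and a constant $C$ such that the following holds for every small $\delta>0$. If $x\neq y$ are sufficiently close, then there are $\eta\in\Omega$ and $n\geq0$ for which the points $x_j=g^j\alpha^\eta x$ and $y_j=g^j\alpha^\eta y$ satisfy:
\begin{enumerate}
\item $\dist(x_n,y_n)\geq\delta/C$;
\item $\dist(x_j,y_j)\leq C\delta\kappa^{j-n}$ for $0\leq j\leq n$;
\item $\dist(x,y)\leq C/J_n(x_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $w=w^E+w^c$ according to $E\oplus E^c$. Every non-zero tangent vector is sent out of $E^c$ by some $D\alpha^\eta$. By compactness, there are a finite set $\Omega$ and $K\geq1$ such that every tangent vector is sent into the cone $\{\|w^c\|\leq K\|w^E\|\}$ by some $\eta\in\Omega$. Choose $\eta$ for the vector $\exp_x^{-1}y$, and let $w_j=\exp_{x_j}^{-1}y_j$. If $x$ and $y$ are close enough, then $\|w_0\|\leq\delta$ and $\|w_0^c\|\leq2K\|w_0^E\|$.

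Suppose that $w_j$ satisfies these two inequalities. Then $w_{j+1}=Dg(w_j)+O(\|w_j\|^2)$, and so
\begin{equation}\label{Step}
\begin{split}
\|w_{j+1}^E\|&=J_1(x_j)\,\|w_j^E\|\,\big(1+O(\|w_j\|)\big),\\
\|w_{j+1}^c\|&\leq\big(2K\kappa+O(\delta)\big)\|w_j^E\| .
\end{split}
\end{equation}
Since $J_1\geq\lambda>\kappa$, for small $\delta$ we get $\|w_{j+1}^c\|\leq2K\|w_{j+1}^E\|$ and $\|w_{j+1}^E\|\geq\kappa\|w_j^E\|$.

Let $n$ be the first time at which $\|w_n\|>\delta$. Then $\|w_n\|=O(\delta)$, and (1) and (2) follow. By (2), the product of the error factors in the first line of \eqref{Step} is bounded away from zero. So $J_n(x_0)\|w_0\|$ is bounded. As $\Omega$ is finite, this gives (3).
\end{proof}

For fixed $\delta$, part (1) and the uniform continuity of $h^{-1}$ give a constant $\delta'>0$ with
\begin{equation}\label{Far}
\dist(hx_n,hy_n)\geq\delta' .
\end{equation}
Write $g'=\beta^b$, so that $hx_j=g'^j\beta^\eta hx$, and likewise for $y$.

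\begin{lemma}\label{NoDual}
Alternative (2) of Corollary \ref{Dichotomy} does not occur.
\end{lemma}

\begin{proof}
In that case $g$ is asymmetric, and \eqref{Asym} and \eqref{DualEq} give $\|Dg'^n\|\leq C\kappa^n$ everywhere. So \eqref{Far} implies $\kappa^{-n}\leq C\dist(hx,hy)$, while Lemma \ref{Separate}(3) gives $\dist(x,y)\leq C\lambda^{-n}$. Hence, for all nearby $x$ and $y$,
\[
\dist(x,y)\leq C\dist(hx,hy)^{\log\lambda/\log\kappa}.
\]
The exponent exceeds $1$. So $h^{-1}$ has zero derivative everywhere, which is absurd.
\end{proof}

Thus \eqref{FEq} holds. Use $F$ to transport $E$, $E^c$ and the metric in \eqref{Prox} to $N$; the sign of $F$ plays no role here. Then $g'$ satisfies \eqref{Prox} with a splitting $E'\oplus E'^c$, the hyperplanes $E'^c_\eta$ have zero intersection at every point, and
\begin{equation}\label{SameJ}
\|D_{hx}g'^n\|=\|D_{hx}g'^n|_{E'}\|=J_n(x).
\end{equation}

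\begin{proposition}\label{Lipschitz}
The conjugacy $h$ is bi-Lipschitz.
\end{proposition}

\begin{proof}
Apply Lemma \ref{Separate} with $\delta$ so small that the vectors $w'_j=\exp_{hx_j}^{-1}hy_j$ are defined and short for $j\leq n$. By \eqref{SameJ},
\[
\|w'_{j+1}\|\leq J_1(x_j)\,\|w'_j\|\,\big(1+O(\|w'_j\|)\big).
\]
As $h$ is H\"older, Lemma \ref{Separate}(2) bounds $\sum_{j\leq n}\|w'_j\|$ independently of $x$ and $y$. Together with \eqref{Far} and Lemma \ref{Separate}(3), this gives
\[
\delta'\leq C_1J_n(x_0)\|w'_0\|\leq C_2\,\frac{\dist(hx,hy)}{\dist(x,y)} .
\]
So $h^{-1}$ is Lipschitz. Lemma \ref{Separate} also applies to $\beta$, and $h^{-1}$ is H\"older. The same argument with $M$ and $N$ exchanged shows that $h$ is Lipschitz.
\end{proof}

\subsection{Smoothness along the fast foliation}
Let $\cL$ and $\cL'$ be the strong unstable foliations of $g$ and $g'$ tangent to $E$ and $E'$. We say that a map is {\bf uniformly smooth} along a foliation if it is $C^\infty$ on each leaf and its leafwise derivatives of each order are bounded.

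\begin{proposition}\label{Fast}
The conjugacy $h$ is uniformly smooth along $\cL$.
\end{proposition}

\begin{proof}
By \eqref{LocalLeaf} and Proposition \ref{Lipschitz}, $h$ sends local leaves of $\cL$ into local leaves of $\cL'$. Using the affine parametrizations, define
\[
H_x=(\Psi'_{hx})^{-1}\circ h\circ\Psi_x
\]
on an interval of fixed size around $0$ in $E(x)$. These maps depend continuously on $x$, and by \eqref{Affine},
\begin{equation}\label{Zoom}
H_{g^nx}=Dg'^n\circ H_x\circ(Dg^n)^{-1}\qquad(n\geq0).
\end{equation}

By Rademacher's theorem and \S\ref{secSRB}, there is a point $x$ with dense forward $g$-orbit at which $h$ is differentiable. Then $H_x$ is differentiable at $0$. Identify the lines $E$ and $E'$ isometrically with $\bR$ along the orbit. By \eqref{SameJ}, the right side of \eqref{Zoom} is $t\mapsto\pm J_n(x)H_x(\pm t/J_n(x))$. Its distance from the linear map $t\mapsto\pm H_x'(0)t$ tends to zero uniformly. Every $z\in M$ is a limit of points $g^nx$ with $n\to\infty$, so every $H_z$ is linear, with slope $\pm H'_x(0)$. The formula $h=\Psi'_{hz}\circ H_z\circ\Psi_z^{-1}$ on local leaves now proves the proposition.
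\end{proof}

\section{Abundance of ample actions}\label{secGen}

\subsection{Openness}

\begin{lemma}\label{Open}
For a finitely generated group, ampleness with respect to $a,b$ is a $C^1$-open condition on the action.
\end{lemma}

\begin{proof}
Conditions (1) and (2) of Definition \ref{Ample} are open, by structural stability and the persistence of dominated splittings. The four bundles depend continuously on the action in the $C^1$ topology. Quadratic density of a family of $i$-planes says that the tensors $e\otimes e$, with $e$ in the lines $\Lambda^iZ$, span the same space as the tensors $e\otimes e$ with $e$ any decomposable $i$-vector. This is witnessed by finitely many members of the family and persists when they are perturbed. By compactness, finitely many $\eta$ suffice for all $x\in M$.
\end{proof}

\subsection{Density}
The bundles are only H\"older, so the usual transversality theorem does not apply. Its place is taken by a count of dimensions. The codimension of the bad set is reduced by a fixed factor, but it can be made as large as we wish.

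\begin{proposition}\label{Dense}
Let $f$ be a $C^\infty$ Anosov diffeomorphism of $M$, and let $\cE$ be a H\"older subbundle of $TM$ of rank $i$, where $0<i<d$. For $\varphi$ in a residual subset of $\Diff^\infty(M)$, the translates of $\cE$ under the group generated by $f$ and $\varphi$ are quadratically dense at every point.
\end{proposition}

\begin{proof}
Let $\theta\in(0,1]$ be a H\"older exponent of $\cE$. Let $s$ be the dimension of the space of quadratic forms on $\Lambda^i\bR^d$, taken modulo those that vanish on all decomposable vectors. Fix $m$ so that $c=m-s+1$ satisfies $\theta c>d$.

Each non-zero element of that space cuts out a subset of the Grassmannian of codimension at least one. Hence the $m$-tuples of $i$-planes that are not quadratically dense form a semialgebraic set of codimension at least $c$. The same holds for
\[
\Sigma=\big\{(R_j)\in\GL(d,\bR)^m:(R_j^{-1}\bR^i)_j\text{ is not quadratically dense}\big\}.
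\]

Let $\Pi$ be the finite set of $f$-periodic points of period less than $m$, and let $K\subset M\setminus\Pi$ be compact. Consider the set of $\varphi$ such that, for every $x\in K$, the $m$ subspaces
\begin{equation}\label{Subspaces}
\big(D_x(\varphi f^j)\big)^{-1}\cE(\varphi f^jx),\qquad0\leq j<m,
\end{equation}
are quadratically dense. This set is open, as in Lemma \ref{Open}. We claim that it is dense.

Fix $\varphi_0$. For $x\in K$ the points $f^jx$, $0\leq j<m$, are distinct. Composing $\varphi_0$ with the flows of finitely many vector fields, we obtain a smooth family $\varphi_t$, with $t$ in a small ball of $\bR^p$, such that
\[
(x,t)\mapsto\big(x,(y_j),(L_j)\big),\qquad y_j=\varphi_t(f^jx),\quad L_j=D_{f^jx}\varphi_t,
\]
is a submersion for $x$ near $K$. Work in local coordinates, and write $\cE(y)=\Theta(y)\bR^i$ with $\Theta$ a $\theta$-H\"older map into $\GL(d,\bR)$. The family \eqref{Subspaces} fails to be quadratically dense exactly when
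\begin{equation}\label{Bad}
L_j=\Theta(y_j)\,R_j\,(D_xf^j)^{-1}\text{ for all }j,\quad\text{for some }(R_j)\in\Sigma .
\end{equation}

The set $\Sigma$ is a countable union of compact pieces of submanifolds of codimension at least $c$. Fix one piece, and a compact set of values of $(x,(y_j))$. When $(x,(y_j))$ ranges over a ball of radius $\epsilon$, the tuples $(L_j)$ in \eqref{Bad} stay within distance $O(\epsilon^\theta)$ of a fixed linear image of that piece. This neighborhood has volume $O(\epsilon^{\theta c})$, so it is covered by $O(\epsilon^{\theta c-md^2})$ balls of radius $\epsilon$. A submersion is locally a projection. It follows that the set of bad pairs $(x,t)$ is a countable union of sets that can each be covered by $O(\epsilon^{\theta c-d-p})$ balls of radius $\epsilon$. Its Hausdorff dimension is therefore at most $d+p-\theta c<p$. So its projection to the parameter ball has measure zero, which proves the claim.

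Exhaust $M\setminus\Pi$ by countably many compact sets $K$, and impose also the open and dense condition $\varphi(\Pi)\cap\Pi=\emptyset$. For the resulting residual set of $\varphi$, quadratic density holds outside $\Pi$. By \eqref{Equiv} the set where it holds is invariant under $\varphi$, so it holds on $\Pi$ as well.
\end{proof}

\section{Conclusion of the proof}\label{secConc}

\begin{proof}[Proof of Theorem \ref{Criterion}]
By Proposition \ref{Fast} and the identity $h=\beta^\eta\circ h\circ(\alpha^\eta)^{-1}$, the map $h$ is uniformly smooth along $\cL_\eta$ for every $\eta\in\Gamma$. These are one-dimensional strong unstable foliations, and by ampleness their tangent lines span $T_xM$ at every $x$. By Proposition \ref{Regularity} below, $u\circ h$ is $C^\infty$ for every $u\in C^\infty(N)$. So $h$ is $C^\infty$. Since $h^{-1}$ is Lipschitz, $Dh$ is everywhere invertible, and $h$ is a diffeomorphism.
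\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let the free group on two generators act through $f$ and $\varphi$, and let $a=b$ be the generator that acts by $f$. Define $\cG$ as the set of $\varphi$ for which this action is ample. It is $C^1$-open by Lemma \ref{Open}. The bundles $E^s$, $E^u$, $E$ and $E^c$ of $f$ are H\"older \cite{BP74}, so $\cG$ is $C^\infty$-dense by Proposition \ref{Dense} and Baire's theorem. Theorem \ref{Criterion} applies to every $\varphi\in\cG$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Zariski}]
By Lemma \ref{Open} and Theorem \ref{Criterion}, it is enough to find $b$ such that $\rho$ is ample with respect to $a,b$.

For $\gamma\in\Gamma$, let $\mu_1\geq\dots\geq\mu_d$ be the moduli of the eigenvalues of $\rho^\gamma$. Benoist \cite{B97} proved that, for a Zariski dense subgroup, the closure of the union of the rays through the vectors $(\log\mu_1,\dots,\log\mu_d)$ has non-empty interior in the hyperplane of vectors with sum zero. So these vectors do not lie in finitely many proper subspaces of that hyperplane. Choose $b$ for which the $\mu_i$ are distinct and different from $1$, and for which $\mu_1\mu_d\neq1$ if $d\geq3$. In the latter case, replace $b$ by $b^{-1}$ if needed so that $\mu_1>\mu_d^{-1}$.

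Use a metric for which the eigenlines of $\rho^b$ are orthogonal. Then $\rho^b$ is proximal, and it is asymmetric if $d\geq3$. Hyperbolic toral automorphisms are transitive. Finally, the orbit of any subspace of $\bR^d$ under $\rho(\Gamma)$ is Zariski dense in its Grassmannian, and hence quadratically dense.
\end{proof}

\appendix
\section{Regularity along several foliations by curves}\label{secReg}

The following is a case of a known regularity principle, and the proof is the Fourier transform argument found in \cite{HK90,RT05}. We include it in the form needed above.

\begin{proposition}\label{Regularity}
Let $u$ be a continuous function on $M$ that is uniformly smooth along each member of a family of one-dimensional strong unstable foliations. If their tangent lines span $T_pM$, then $u$ is $C^\infty$ near $p$.
\end{proposition}

\begin{proof}
Choose members $\cL_1,\dots,\cL_d$ of the family and coordinates centered at $p$ such that $\cL_i$ is tangent to the $i$-th axis at $p$. Near $p$ the leaves of $\cL_i$ are curves $t\mapsto c(z,t)$, where $t$ is the $i$-th coordinate and $z=c(z,0)$. The map $z\mapsto c(z,t)$ is a holonomy between coordinate hyperplanes. Let $q(z,t)$ be its Jacobian with respect to Lebesgue measure.

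All $t$-derivatives of $c$ are bounded uniformly in $z$. The same is true of $q$, by \eqref{JacFormula}. Indeed, let $\psi$ be the diffeomorphism that defines $\cL_i$. The function $\log Q$ and the factors $\omega$ are uniformly smooth along the leaves. By \eqref{Affine}, the leafwise derivatives of $\psi^{-n}$ of each positive order decay exponentially in $n$. So the logarithm of the product in \eqref{JacFormula} converges with all its leafwise derivatives.

Let $\chi$ be a smooth cutoff function equal to $1$ near $p$. Given $\xi\in\bR^d$, choose $i$ with $|\xi_i|\geq|\xi|/\sqrt d$. Then
\[
\widehat{\chi u}(\xi)=\int\!\!\int(\chi u)\big(c(z,t)\big)\,q(z,t)\,e^{-\sqrt{-1}\langle\xi,c(z,t)\rangle}\di t\di z .
\]
If the support of $\chi$ is small enough, independently of $\xi$, then $|\partial_t\langle\xi,c(z,t)\rangle|\geq|\xi|/(2\sqrt d)$ on it. Repeated integration by parts in $t$ gives $\widehat{\chi u}(\xi)=O(|\xi|^{-n})$ for every $n$. Hence $\chi u$ is $C^\infty$.
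\end{proof}

\end{document}
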